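# Learning Intersections of Halfspaces in Quasi-Polynomial Time with Localized One-Step Updates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many binary outcomes are composites: a unit succeeds only if it meets each of many linear criteria, and the individual criteria are not observed. Estimating the success region is the problem of learning an intersection of halfspaces. For $p$ halfspaces in $d$ dimensions and error $\varepsilon$, the best general running time under the uniform distribution on the hypercube has been $d^{O(\log p/\varepsilon^2)}$, which is exponential in $d$ at inverse-polynomial error. In this paper, we give an algorithm that runs in time $d^{O(\log^4(p/\varepsilon))}$. It uses random examples only, allows arbitrary weights, and returns an intersection of $O(p\log(1/\varepsilon))$ halfspaces. For Gaussian covariates the time is $(dp/\varepsilon)^{O(\log(p/\varepsilon))}$. The method repeatedly localizes at an initial estimate of one hyperplane and updates that estimate on an independent sample. The guarantees extend to arbitrary one-sided misclassification, to covariate distributions with a bounded density ratio, and to samples that contain successes only.

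## 1 Introduction

Studies with multiple outcomes often record only whether all of them are acceptable. When each outcome is a linear threshold of the covariates $Z\in\mathbb R^d$, the recorded outcome is
$$Y=\mathbf 1\{Z\in K\},\qquad K=\{z:\langle a_j,z\rangle\le b_j,\ j=1,\dots,p\}.$$
Polynomially many observations determine $K$ up to a set of small probability, so the difficulty is computational. For unrestricted covariate distributions the problem is hard under cryptographic assumptions (Klivans and Sherstov, 2009). Most work therefore concerns the uniform distribution on $\{-1,1\}^d$ and the Gaussian distribution.

In both settings, the best bound we know for large $p$ is $d^{O(\log p/\varepsilon^2)}$ (Kane, 2014; Klivans et al., 2008). Intersections of Boolean clauses, by contrast, can be learned under the uniform distribution in time $d^{O(\log(p/\varepsilon))}$ (Verbeurgt, 1990). To our knowledge, it has remained open whether intersections of general halfspaces can be learned in time quasi-polynomial in $d$, $p$ and $1/\varepsilon$.

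The first obstacle is that a failure does not reveal which criterion was violated. All we know about one halfspace is that it contains every success. The other halfspaces select the successes in an unknown way, so the mean of the successes can point in an unrelated direction.

The second obstacle is the discontinuity at the boundary. The bounds above come from approximating $\mathbf 1_K$ by a polynomial. Even one halfspace can require degree of order $\varepsilon^{-2}$, so that approach cannot give a polylogarithmic exponent.

Our method resembles the treatment of quantile effects by Du et al. (2024). Their nuisance function depends on an unknown threshold. They fix the threshold at an initial estimate and make a one-step update on independent data. After conditioning, only finitely many empirical averages need control, at a cost logarithmic in their number. We make a similar update to an unknown hyperplane and iterate it. Specifically, (i) we restrict attention to the successes that the current estimate excludes; (ii) we use them to find a direction correlated with the current error; and (iii) we select from the resulting finite list of halfspaces on a further sample.

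The new ingredient is step (ii), which takes the place of an influence function. It needs only constant accuracy, and polynomials of degree $O(\log(p/\varepsilon))$ suffice for it. This leads to our main result, Theorem 5, with running times
$$d^{O(\log^4(p/\varepsilon))}\ \text{ on the hypercube},\qquad (dp/\varepsilon)^{O(\log(p/\varepsilon))}\ \text{ in Gaussian space}.$$
For example, take $p=d$ and $\varepsilon=1/d$. The earlier bounds are exponential in $d$, and these are quasi-polynomial.

**Organization.** Section 2 develops a general method for estimating a direction from one-sided information. Section 3 states the model. Section 4 analyzes the iterated update for one halfspace, and Section 5 combines the estimates for all $p$ halfspaces. Related work is reviewed in Appendix A, and the proofs are in Appendices B–E.

**Notation.** We take $d\ge2$. The reference measure $\pi$ is either uniform on $\{-1,1\}^d$ or $\mathcal N(0,I_d)$. With $\|\cdot\|$ the Euclidean norm, both satisfy
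$$\pi\{z:\langle v,z\rangle>t\|v\|\}\le e^{-t^2/2},\qquad v\in\mathbb R^d,\ t\ge0.\tag{1}$$
A halfspace is a set $\{z:\langle a,z\rangle\le b\}$, where $a=0$ is allowed. The empirical measure of $n$ observations is $\mathbb P_n$. All constants are absolute. Running time counts real arithmetic operations and random draws. Throughout, $R\ge4$ is an even integer, chosen in Section 5, and
$$\ell=R^2/2,\qquad \xi=e^{-\ell}.$$

## 2 Direction estimation from one-sided information

We first study a function $h$ with values in $[0,1]$ that vanishes far out in an unknown direction $r$. No other structure is assumed. The aim is to find a vector with constant correlation with $r$.

Let $Q_x$ be the law of a noisy copy of $x$. On the hypercube, each coordinate is independently kept with probability $1/2$ and otherwise redrawn uniformly. In the Gaussian case, $Q_x=\mathcal N(x/2,\frac34I_d)$. In both cases $Q_x$ has mean $x/2$, and the kernel is reversible with respect to $\pi$. Define
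$$g_h(x)=\int h\,dQ_x,\qquad V_h(x)=\int (z-x/2)\,h(z)\,Q_x(dz).$$

Let $\chi_\kappa$ be the orthonormal Walsh or Hermite basis, let $|\kappa|$ denote the degree, and put $h_\kappa=\int h\chi_\kappa\,d\pi$. Then
$$g_h=\sum_\kappa2^{-|\kappa|}h_\kappa\chi_\kappa,\qquad V_h=\tfrac32\nabla g_h.\tag{2}$$
On the hypercube, $\nabla$ is the gradient of the multilinear extension. The second identity is checked in Lemma B.2.

Fix the parameters
$$C_1=15000,\quad k=6272\,\ell,\quad \beta=\xi^{C_1+2},\quad \eta=\beta^3\xi^2,\quad c_0=1/246.$$
We have not tried to optimize them. Call a unit vector $r$ *spread* if $\pi\{\langle r,z\rangle\ge14R\}\ge\xi^{C_1}$. In the Gaussian case every unit vector is spread. On the hypercube, a unit vector that is not spread has norm at least $1/2$ on at most $k$ coordinates (Lemma B.1).

**Lemma 1 (Identification of a direction).** *Let $r$ be a spread unit vector. Suppose that $0\le h\le1$, that $\int h\,d\pi\ge\xi/2$, and that $h(z)=0$ whenever $\langle r,z\rangle>2R$. Then there is a set $G$ with $\pi(G)\ge\beta$ such that*
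$$\|V_h(x)\|\ge\beta\quad\text{and}\quad-\langle r,V_h(x)\rangle\ge2c_0\|V_h(x)\|\qquad\text{for all }x\in G.$$

The set $G$ consists of points far on the side where $h$ vanishes. A noisy copy of such a point must move a long way in direction $-r$ to reach the support of $h$. This displacement is a fixed fraction of the total mean displacement, whatever else $h$ depends on.

By (2), the high-degree terms of $V_h$ decay geometrically. Let $D=\lceil\log_2(1/\eta)\rceil$. Given estimates $\hat h_\kappa$ for $|\kappa|\le D$, set
$$\hat V=\tfrac32\sum_{|\kappa|\le D}2^{-|\kappa|}\hat h_\kappa\nabla\chi_\kappa.$$
A *proposal* is a random vector $v$ generated by one of the following rules, each chosen with probability $1/3$:

1. Set $v=0$.
2. Draw $X\sim\pi$ independently and set $v=-\hat V(X)/\|\hat V(X)\|$, with $v=0$ if $\hat V(X)=0$.
3. Draw a uniform set of $\min(k,d)$ coordinates, and then a uniform unit vector supported on it.

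**Lemma 2 (Estimation of a direction).** *Let $r$ be any unit vector, and let $0\le h\le1$. Assume:*

1. *Mass: $\int h\,d\pi\ge\xi$.*
2. *One-sidedness: $\int h(z)\mathbf 1\{\langle r,z\rangle>2R\}\,d\pi(z)\le\eta$.*
3. *Estimation error: each $\hat h_\kappa$ is unbiased with variance at most $1/n$, where $n\ge(d+1)^D/\eta$.*

*Then the proposal satisfies $\mathbb P(\langle r,v\rangle\ge c_0)\ge q$. Here $q=\beta/6$ in the Gaussian case, and $q=\min\{\beta/6,(3d)^{-k}/3\}$ on the hypercube.*

The success probability is small, but the correlation $c_0$ does not depend on $\xi$ or $d$. A constant number of successful proposals will therefore halve the estimation error.

## 3 Composite outcomes with unobserved components

### 3.1 Model and assumptions

We observe independent copies of $(Z,Y)$ with $Y\in\{0,1\}$. The integer $p\ge1$, the accuracy $\varepsilon\in(0,1/2)$ and a bound $B\ge1$ are given.

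**Assumption 1 (Overlap).** The law of $Z$ has a density with respect to $\pi$ that is at most $B$.

**Assumption 2 (One-sided outcome).** There is an intersection $K$ of $p$ halfspaces with
$$\mathbb P(Y=1,\ Z\notin K)\le\{\varepsilon/(pB)\}^{C_*},$$
where $C_*$ is a sufficiently large absolute constant.

The classical problem has $B=1$ and $Y=\mathbf 1\{Z\in K\}$. In general, the density of $Z$ may be unknown, and the conditional law of $Y$ inside $K$ is unrestricted. Define
$$w(z)=\frac1B\,\mathbb P(Y=1\mid Z=z)\,\frac{d\mathbb P_Z}{d\pi}(z)\in[0,1].$$
Then $\mathbb P(Y=1,Z\in A)=B\int_Aw\,d\pi$ for every measurable set $A$.

### 3.2 Reduction to a margin

The iteration must stop at a finite precision. On the hypercube, a halfspace can have exponentially large weights, with many points extremely close to its boundary. The next lemma replaces it by a nearby halfspace with a margin. The replacement is used only in the analysis.

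**Lemma 3 (Approximation with a margin).** *For each $\zeta\in(0,1/2)$ there is $\delta=\delta(\zeta)\in(0,1/2)$ with the following property. For every halfspace $H$, there are $a$ and $b_0$ with $\|a\|\le1$ and $|b_0|\le1$, and a set $E$ with $\pi(E)\le\zeta$, such that for $z\notin E$,*
$$\langle a,z\rangle\le b_0-\delta\ \text{ if }z\in H,\qquad \langle a,z\rangle\ge b_0+\delta\ \text{ if }z\notin H.$$
*One can take $\log(1/\delta)=O(\log^3(1/\zeta))$ on the hypercube, and $\delta=\zeta^2$ in the Gaussian case.*

The hypercube case is a consequence of the structural theorem of De et al. (2014), stated in Appendix C. It is the only substantial external result that we use.

## 4 Localized one-step estimation

Suppose that all successes satisfy $\langle a,z\rangle\le b$, and that $u$ is an initial estimate with $\|a-u\|\le\theta$. By (1), the halfspace $\{\langle u,z\rangle\le b-\theta R\}$ is almost contained in the true one. If it also contains almost all successes, it is an adequate estimate.

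Otherwise, many successes lie outside it, and each of them satisfies
$$\langle a-u,z\rangle<\theta R.$$
These observations carry one-sided information about the *error* $a-u$, so Lemma 2 applies to them.

Take $\delta=\delta(\eta/2)$ from Lemma 3, decreased by at most a factor of two so that $1/\delta$ is an integer. Put $\theta_s=(1-c_0^2/2)^s$, and let $S$ be the least integer with $\theta_SR\le\delta/4$.

---

**Algorithm 1: Iterated one-step estimation of a halfspace**

1. Draw $b$ uniformly from $(\delta/2)\mathbb Z\cap[-1,1]$, and set $u_0=0$. Write $\hat H_s=\{z:\langle u_s,z\rangle\le b-\theta_sR\}$.
2. For $s=0,\dots,S-1$:
   - On a new sample of size $n=\lceil(d+1)^D/\eta\rceil$, compute
   $$\hat h_\kappa=B^{-1}\,\mathbb P_n\big[Y\,\mathbf 1\{Z\notin\hat H_s\}\,\chi_\kappa(Z)\big],\qquad|\kappa|\le D.$$
   - Draw a proposal $v$ from these coefficients, and set $u_{s+1}=u_s+c_0\theta_sv$.
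3. Return $\hat H_0,\dots,\hat H_S$.

---

**Proposition 4 (Recovery of one component).** *Suppose Assumption 1 holds. Let $H$ be a halfspace with $\int_{H^c}w\,d\pi\le\eta/2$. With probability at least $(\delta/5)q^S$, some halfspace returned by Algorithm 1 satisfies*
$$\int_{\hat H_s^c}w\,d\pi\le2\xi\qquad\text{and}\qquad\pi(\hat H_s\setminus H)\le2\xi.\tag{3}$$

The degree $D$ and the sample size $n$ are the same at every step, although $\theta_s$ becomes very small. The reason is that an update is needed only while the excluded successes have mass above $2\xi$. In particular, we never need to describe the distribution of $Z$ within a thin slab.

## 5 Simultaneous estimation

### 5.1 Selection from a finite list

Enough repetitions of Algorithm 1 produce a list with an adequate estimate of each of the $p$ halfspaces. Conditional on this list, selection involves only finitely many events. Let $\alpha\in(0,1/2)$ be the allowed failure probability, and set
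$$J=\lceil p\log(8/\varepsilon)\rceil,\qquad\tau=\frac{\varepsilon}{16J}.$$
Let $R\ge4$ be the smallest even integer for which $2B\xi\le\tau$.

---

**Algorithm 2: Estimation of an intersection of halfspaces**

1. Run Algorithm 1 independently $M=\lceil5\delta^{-1}q^{-S}\log(2p/\alpha)\rceil$ times. Let $\mathcal L$ consist of $\mathbb R^d$ and all returned halfspaces.
2. Draw a new sample of size $n'=\lceil\tau^{-2}\log(8|\mathcal L|^J/\alpha)\rceil$.
3. Screening: set $\mathcal L'=\{H\in\mathcal L:\mathbb P_{n'}(Y=1,Z\notin H)\le2\tau\}$.
4. Set $K_0=\mathbb R^d$. For $i=1,\dots,J$, choose $H\in\mathcal L'$ to minimize $\mathbb P_{n'}(Z\in K_{i-1}\cap H)$, and set $K_i=K_{i-1}\cap H$.
5. Return $\hat K=K_J$.

---

Write $\operatorname{err}(A)=\mathbb P(Y\ne\mathbf 1\{Z\in A\})$.

**Theorem 5 (Learning intersections of halfspaces).** *Suppose Assumptions 1 and 2 hold, and let $L=\log(pB/\varepsilon)$. Algorithm 2 returns an intersection $\hat K$ of at most $\lceil p\log(8/\varepsilon)\rceil$ halfspaces with the following properties.*

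- *(Accuracy) With probability at least $1-\alpha$,*
$$\operatorname{err}(\hat K)\le\operatorname{err}(K)+\varepsilon\qquad\text{and}\qquad\mathbb P(Y=1,Z\notin\hat K)\le\varepsilon.$$
*In particular, if $Y=\mathbf 1\{Z\in K\}$, then $\mathbb P(Z\in K\triangle\hat K)\le\varepsilon$ on this event.*
- *(Complexity) Up to a factor polynomial in $\log(2/\alpha)$, the sample size and running time are $d^{O(L^4)}$ on the hypercube, and $d^{O(L)}e^{O(L^2)}$ in the Gaussian case.*

On the hypercube, a quasi-polynomial bound is the natural target. A parity of $\lfloor\log_2p\rfloor$ variables is an intersection of at most $p$ halfspaces. Statistical query algorithms therefore need complexity $d^{\Omega(\log p)}$ when $\log_2p\le\sqrt d$ (Blum et al., 1994).

**Remark (Finite precision).** Proposition 4 uses only $\|v\|\le1$ and a constant lower bound on $\langle r,v\rangle$. Proposals may thus be rounded to rational vectors at the price of halving $c_0$. On the hypercube all other computed quantities are rational, so the bound also holds for bit operations.

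### 5.2 Two consequences

The case $p=1$ is known as reliable learning of a halfspace. For Gaussian covariates and halfspaces of arbitrary bias, Diakonikolas et al. (2024) obtained time $d^{O(\log(1/\varepsilon))}2^{\operatorname{poly}(1/\varepsilon)}$. The next result makes the second factor quasi-polynomial and also covers the hypercube.

**Corollary 6 (One-sided misclassification).** *Suppose $Z\sim\pi$ and $\mathbb P(Y=1,Z\notin H)=0$ for a halfspace $H$. With probability at least $0.9$, one can find a single halfspace $\hat H$ with*
$$\mathbb P(Y=1,Z\notin\hat H)\le\varepsilon,\qquad\operatorname{err}(\hat H)\le\operatorname{err}(H)+\varepsilon.$$
*The time is $(d/\varepsilon)^{O(\log(1/\varepsilon))}$ in the Gaussian case, and $d^{O(\log^4(1/\varepsilon))}$ on the hypercube.*

The failures need not be observed at all.

**Corollary 7 (Truncated samples).** *Let $K$ be an intersection of $p$ halfspaces with $\pi(K)\ge\gamma$, where $\gamma>0$ is known. From samples of $\pi(\cdot\mid K)$, one can find $\hat K$ with $\pi(K\triangle\hat K)\le\varepsilon\,\pi(K)$ with probability at least $0.9$. The time is as in Theorem 5 with $L=\log\{p/(\varepsilon\gamma)\}$.*

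## 6 Discussion

We have shown that intersections of halfspaces can be learned in quasi-polynomial time under the uniform and Gaussian distributions. Low-degree polynomials are used only to estimate a direction to constant accuracy. High accuracy comes from localizing at the current estimate and repeating the update on new data.

The results have several limitations. First, the constants are very large, and we make no claim of practical efficiency. For fixed $\varepsilon$, the exponent of Kane (2014) is smaller than ours on the hypercube. Three of our four logarithms come from Lemma 3, so a better margin would improve the exponent directly.

Second, successes outside $K$ are tolerated only at a polynomially small rate, whereas polynomial regression handles arbitrary label noise. Third, Lemma 2 relies on an explicit orthogonal expansion, and we do not know whether it extends to all log-concave distributions.

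---

# Supplementary material

| Appendix | Content |
|---|---|
| A | Related work |
| B | Proofs of Lemmas 1 and 2, and helper lemmas |
| C | Proof of Lemma 3 |
| D | Proof of Proposition 4 |
| E | Proofs of Theorem 5 and Corollaries 6 and 7 |

## A Related work

On the hypercube, Klivans et al. (2004) learned intersections of $p$ halfspaces in time $d^{O(p^2/\varepsilon^2)}$ with the low-degree algorithm of Linial et al. (1993). They also gave algorithms for few halfspaces with small weights. Harsha et al. (2012) made the exponent polylogarithmic in $p$ for regular halfspaces, and Kane (2014) obtained $d^{O(\log p/\varepsilon^2)}$ without regularity.

For Gaussian covariates, Klivans et al. (2008) used surface area to bound the approximation degree. Vempala (2010) made the dependence on $d$ polynomial by reducing to the span of the normals. The remaining cost is exponential either in $p$ or in a power of $1/\varepsilon$. For constant $p$, his algorithm is faster than ours. Kontonis et al. (2019) applied the surface area method to truncated samples.

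Reliable learning, and its use for learning a combination of concepts one component at a time, are due to Kalai et al. (2012). The closest algorithms to ours are those of Diakonikolas et al. (2022, 2024) for a single halfspace with Gaussian covariates. They also localize, estimate moments of logarithmic degree, and make random updates that succeed with small probability. Localization for halfspaces is older; see Awasthi et al. (2017). Lemma 2 differs by giving constant correlation with the error at quasi-polynomial cost, for any bias and also on the hypercube.

Several other ingredients are borrowed or have precedents. Updating an initial estimate on independent data also appears in Du et al. (2024), and localization of nuisance functions at an initial estimate was developed by Kallus et al. (2024). Evaluating at a random point to isolate a direction resembles the random reweighting of Barak et al. (2015). Identity (2) is a form of Tweedie's formula. The bound on the conditional mean in Lemma 1 is the level-one inequality (O'Donnell, 2014, Chapter 5). Lemma B.1 uses the blocking argument of Montgomery-Smith (1990), and Algorithm 2 uses the standard greedy covering argument.

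## B Proofs in Section 2

### B.1 Proof of Lemma 1

Write $g=g_h$ and $V=V_h$. Define
$$A=\{x:\langle r,x\rangle\ge6R\},\qquad G=\{x\in A:g(x)\ge\beta\}.$$

**Part (1) The measure of $G$.** Fix $z$ with $\langle r,z\rangle\ge-2R$, and let $U\sim\pi$. On the hypercube, a draw from $Q_z$ can be written as
$$X=\tfrac12(z+U)+\tfrac12\,\sigma\circ(z-U),$$
where $\sigma$ is an independent vector of uniform signs and $\circ$ is the coordinatewise product. Given $U$, the second term is symmetric, so its inner product with $r$ is nonnegative with probability at least $1/2$. If this happens and $\langle r,U\rangle\ge14R$, then $\langle r,X\rangle\ge6R$.

In the Gaussian case $X=z/2+(\sqrt3/2)U$, and $\langle r,U\rangle\ge14R$ alone implies $X\in A$. Since $r$ is spread, in both cases
$$Q_z(A)\ge\xi^{C_1}/2.$$

By (1), $\pi\{\langle r,z\rangle<-2R\}\le\xi^4$. Using reversibility and $\xi\le e^{-8}$, we get
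$$\int_Ag\,d\pi=\int h(z)Q_z(A)\,d\pi(z)\ge\Big(\frac\xi2-\xi^4\Big)\frac{\xi^{C_1}}2\ge2\beta.$$
The set $A\setminus G$ contributes at most $\beta$ to this integral. Because $g\le1$, it follows that $\pi(G)\ge\beta$.

**Part (2) The direction of $V$ on $G$.** Fix $x\in G$, and let $m=V(x)/g(x)$. This is the mean of $z-x/2$ under the probability measure $h\,dQ_x/g(x)$. That measure is supported on $\{\langle r,z\rangle\le2R\}$, so
$$-\langle r,m\rangle\ge3R-2R=R.\tag{4}$$

For every vector $t$, we have $\int e^{\langle t,z-x/2\rangle}Q_x(dz)\le e^{\|t\|^2/2}$. This is Hoeffding's lemma on the hypercube and a direct computation in the Gaussian case. Jensen's inequality and $h\le1$ now give
$$e^{\|m\|^2}\le\frac1{g(x)}\int e^{\langle m,z-x/2\rangle}h(z)\,Q_x(dz)\le\frac{e^{\|m\|^2/2}}\beta.$$
Hence $\|m\|^2\le2\log(1/\beta)=(C_1+2)R^2\le(123R)^2$.

Together with (4), this gives $-\langle r,m\rangle\ge\|m\|/123=2c_0\|m\|$. Finally, $\|V(x)\|=g(x)\|m\|\ge\beta R\ge\beta$. ∎

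### B.2 Proof of Lemma 2

**Part (1) Spread directions.** Let $h^0(z)=h(z)\mathbf 1\{\langle r,z\rangle\le2R\}$. Since $\eta\le\xi/2$, Lemma 1 applies to $h^0$ and gives a set $G$. Write $V^0=V_{h^0}$. Because $0\le h-h^0\le1$, we also have $\int(h-h^0)^2d\pi\le\eta$.

Set $\hat h_\kappa=0$ for $|\kappa|>D$. By Lemma B.2,
$$\mathbb E\|\hat V(X)-V^0(X)\|^2=\sum_\kappa\tfrac94|\kappa|4^{-|\kappa|}\,\mathbb E(\hat h_\kappa-h^0_\kappa)^2.$$
The weight $\frac94j4^{-j}$ is at most $1$ for all $j$, and at most $2^{-D}$ for $j>D$. There are at most $(d+1)^D$ indices of degree at most $D$. Unbiasedness and Parseval's identity therefore give
$$\mathbb E\|\hat V(X)-V^0(X)\|^2\le\frac{(d+1)^D}n+\int(h-h^0)^2d\pi+2^{-D}\le3\eta.$$

By Markov's inequality and $\xi^2\le e^{-16}$,
$$\mathbb P\big(\|\hat V(X)-V^0(X)\|>c_0\beta/2\big)\le\frac{12\eta}{c_0^2\beta^2}=\frac{12\xi^2}{c_0^2}\,\beta\le\frac\beta2.$$
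Thus, with probability at least $\beta/2$, we have both $X\in G$ and $\|\hat V(X)-V^0(X)\|\le c_0\beta/2$. On this event $\hat V(X)\ne0$ and
$$\left\|\frac{\hat V(X)}{\|\hat V(X)\|}-\frac{V^0(X)}{\|V^0(X)\|}\right\|\le\frac{2\|\hat V(X)-V^0(X)\|}{\|V^0(X)\|}\le c_0.$$
Rule 2 then gives $\langle r,v\rangle\ge c_0$. That rule is chosen with probability $1/3$, so the success probability is at least $\beta/6$.

**Part (2) The remaining directions.** If $r$ is not spread, we are on the hypercube. Lemma B.1 gives a set $I$ of $\min(k,d)$ coordinates with $\|r_I\|\ge1/2$. Rule 3 selects $I$ with probability at least $d^{-k}$.

The unit sphere of $\mathbb R^I$ is covered by at most $3^k$ caps of Euclidean radius $1$, so each such cap has probability at least $3^{-k}$. On the cap centered at $r_I/\|r_I\|$, we have $\langle r,v\rangle\ge\|r_I\|/2\ge1/4\ge c_0$. The success probability is therefore at least $(3d)^{-k}/3$. ∎

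### B.3 Helper lemmas

**Lemma B.1 (Lower bounds for tails).** *In the Gaussian case, every unit vector is spread. On the hypercube, let $I$ index the $\min(k,d)$ largest coordinates of a unit vector $r$ in absolute value. If $\|r_I\|<1/2$, then $r$ is spread.*

*Proof.* We have $\sqrt k/4=14R$ and $\frac12(3/32)^k\ge\xi^{C_1}$. It therefore suffices to show that
$$\pi\{\langle r,z\rangle\ge\sqrt k/4\}\ge\tfrac12(3/32)^k.$$

In the Gaussian case, $\langle r,z\rangle$ has the law of a sum of $k$ independent $\mathcal N(0,1/k)$ variables. Each exceeds $1/(4\sqrt k)$ with probability greater than $0.4$, which proves the bound.

On the hypercube, $\|r_I\|<1/2$ implies that $d>k$, that $r_i^2\le1/(4k)$ for $i\notin I$, and that $\sum_{i\notin I}r_i^2>3/4$. By adding coordinates one at a time, we can form $k$ disjoint blocks outside $I$, each with squared norm in $[1/(4k),1/(2k)]$.

Let $T$ be the sum of $r_iz_i$ over one block. It is symmetric and satisfies $\mathbb ET^4\le3(\mathbb ET^2)^2$. The Paley–Zygmund inequality gives $\mathbb P(T^2\ge\mathbb ET^2/4)\ge3/16$, and hence
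$$\mathbb P\big(T\ge1/(4\sqrt k)\big)\ge3/32.$$
The sum over all coordinates outside the blocks is nonnegative with probability at least $1/2$. These $k+1$ events are independent, which proves the bound. ∎

**Lemma B.2 (Gradient identities).** *For bounded $h$, we have $V_h=\frac32\nabla g_h$. Also, $\int\|\nabla f\|^2d\pi=\sum_\kappa|\kappa|f_\kappa^2$ whenever the right side is finite.*

*Proof.* On the hypercube, write $h=h'+z_ih''$, where $h'$ and $h''$ do not depend on $z_i$. Under $Q_x$ the coordinates are independent, and $z_i$ has mean $x_i/2$ and variance $3/4$. Hence $(V_h)_i=\frac34\int h''dQ_x$, while $\partial_ig_h=\frac12\int h''dQ_x$.

In the Gaussian case, the gradient in $x$ of the log density of $Q_x$ at $z$ is $\frac23(z-x/2)$. Differentiating under the integral gives the first identity.

For the second, $\partial_i\chi_\kappa=\sqrt{\kappa_i}\,\chi_{\kappa-e_i}$ in both bases, where $e_i$ is the $i$th coordinate vector. The claim follows from orthonormality. ∎

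## C Proof of Lemma 3

We use the following result.

**Theorem C.1 (De et al., 2014, main structural theorem).** *There is an absolute constant $C$ with the following property. Let $f:\{-1,1\}^d\to\{-1,1\}$ be a linear threshold function, let $g:\{-1,1\}^d\to[-1,1]$ be arbitrary, and let $t\in(0,1/2)$. If*
$$\Big\{\sum_{|\kappa|\le1}(f_\kappa-g_\kappa)^2\Big\}^{1/2}\le\exp\{-C\log^3(1/t)\},$$
*then $\int|f-g|\,d\pi\le t$.*

**Part (1) The hypercube.** Let $f=2\mathbf 1_H-1$ and $\lambda=\exp\{-C\log^3(2/\zeta)\}$. Define $\Psi(y)=y^2/2$ for $|y|\le1$, and $\Psi(y)=|y|-1/2$ otherwise. Among affine functions $F(z)=F_0+\langle F_1,z\rangle$, minimize
$$\int\{\Psi(F)-fF\}\,d\pi+\frac{\lambda^2}2\big(F_0^2+\|F_1\|^2\big).$$
The integrand is at least $-1/2$, and the objective vanishes at $F=0$. So a minimizer exists and satisfies $F_0^2+\|F_1\|^2\le\lambda^{-2}$.

Let $g=\Psi'(F)$, which is $F$ clipped to $[-1,1]$. The first-order conditions say that the coefficients of $f-g$ of degree at most one equal $\lambda^2(F_0,F_1)$. Their norm is at most $\lambda$, so Theorem C.1 gives $\int|f-g|\,d\pi\le\zeta/2$.

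On $E=\{fF<1/2\}$ we have $|f-g|\ge1/2$, and hence $\pi(E)\le\zeta$. The claim holds with $a=-\lambda F_1$, $b_0=\lambda F_0$ and $\delta=\lambda/2$.

**Part (2) The Gaussian case.** If $H$ or its complement has measure at most $\zeta$, let $E$ be that set, and take $a=0$ with $b_0=-1$ or $b_0=1$ respectively.

Otherwise $H=\{\langle a',z\rangle\le b'\}$ with $\|a'\|=1$, and $|b'|\le1/\zeta$ by Chebyshev's inequality. Take $(a,b_0)=\zeta(a',b')$ and $E=\{|\langle a',z\rangle-b'|<\zeta\}$. Then $\pi(E)\le2\zeta/\sqrt{2\pi}\le\zeta$, and the margin outside $E$ is at least $\zeta^2$. ∎

## D Proof of Proposition 4

Apply Lemma 3 to $H$ with $\zeta=\eta/2$ to obtain $a$, $b_0$ and $E$. The grid for $b$ has at most $5/\delta$ points. With probability at least $\delta/5$, the algorithm therefore draws $b$ with $|b-b_0|\le\delta/2$.

We condition on such a draw. Outside $E$, every $z\in H$ satisfies $\langle a,z\rangle\le b-\delta/2$, and every $z\notin H$ satisfies $\langle a,z\rangle>b$. Consequently,
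$$\int w(z)\mathbf 1\{\langle a,z\rangle>b-\delta/2\}\,d\pi(z)\le\eta,\qquad\pi\big(\{\langle a,z\rangle\le b\}\setminus H\big)\le\eta.\tag{5}$$

Call step $s$ *accurate* if $\|a-u_s\|\le\theta_s$. Step $0$ is accurate because $\|a\|\le1$. Call a step *successful* if it is accurate and $\int_{\hat H_s^c}w\,d\pi\le2\xi$.

**Part (1) A successful step satisfies (3).** If $z\in\hat H_s$ and $\langle a,z\rangle>b$, then $\langle a-u_s,z\rangle>\theta_sR$. At an accurate step, (1) bounds the measure of such points by $\xi$. By (5),
$$\pi(\hat H_s\setminus H)\le\xi+\eta\le2\xi.$$

**Part (2) If step $S$ is accurate, it is successful.** If $z\notin\hat H_S$ and $\langle a,z\rangle\le b-\delta/2$, then
$$\langle u_S-a,z\rangle>\delta/2-\theta_SR\ge\theta_SR.$$
By (1) and (5), $\int_{\hat H_S^c}w\,d\pi\le\xi+\eta\le2\xi$.

**Part (3) The one-step update.** Condition on the history up to a step $s<S$ that is accurate but not successful. We show that step $s+1$ is accurate with probability at least $q$. Write $\theta=\theta_s$ and $\Delta=\|a-u_s\|$.

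If $\Delta\le\theta/2$, the proposal $v=0$ suffices, because $\theta_{s+1}\ge\theta/2$. It has probability at least $1/3\ge q$.

Otherwise, let $r=(a-u_s)/\Delta$ and $h=w\mathbf 1_{\hat H_s^c}$. Both are fixed given the history. We verify the three conditions of Lemma 2.

1. We have $\int h\,d\pi>2\xi$, because the step is not successful.
2. If $z\notin\hat H_s$ and $\langle a,z\rangle\le b$, then $\langle r,z\rangle<\theta R/\Delta<2R$. One-sidedness therefore follows from (5).
3. The new sample is independent of the history, so $\hat h_\kappa$ is unbiased for $h_\kappa$. By Assumption 1, its variance is at most $\mathbb E[\chi_\kappa(Z)^2]/(nB^2)\le1/n$.

Hence $\langle r,v\rangle\ge c_0$ with probability at least $q$. On this event,
$$\|a-u_{s+1}\|^2\le\Delta^2-2c_0^2\theta\Delta+c_0^2\theta^2\le(1-c_0^2)\theta^2\le\theta_{s+1}^2.$$
The second inequality holds at $\Delta=0$ and at $\Delta=\theta$, and therefore on $[0,\theta]$ by convexity.

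**Part (4) Combining the steps.** Let $\mathcal E_s$ be the event that step $s$ is accurate or that some earlier step is successful. Then $\mathcal E_0$ is certain, and Part (3) gives $\mathbb P(\mathcal E_{s+1})\ge q\,\mathbb P(\mathcal E_s)$. Thus $\mathbb P(\mathcal E_S)\ge q^S$.

On $\mathcal E_S$, some step is successful by Part (2), and it satisfies (3) by Part (1). Including the draw of $b$ gives the probability $(\delta/5)q^S$. ∎

## E Proofs in Section 5

### E.1 Proof of Theorem 5

Write $K=H_1\cap\dots\cap H_p$. The choice of $R$ gives $\ell=O(L)$, so $\eta/2\ge e^{-C_*L}$ for a sufficiently large absolute constant $C_*$. By Assumption 2, Proposition 4 applies to each $H_j$.

**Part (1) The list.** For a fixed $j$, the probability that all $M$ runs fail is at most $\exp(-M\delta q^S/5)\le\alpha/(2p)$. Recall that $2B\xi\le\tau$. With probability at least $1-\alpha/2$, there are therefore $H_1',\dots,H_p'\in\mathcal L$ such that
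$$\mathbb P(Y=1,Z\notin H_j')\le\tau,\qquad\mathbb P(Z\in H_j'\setminus H_j)\le\tau.$$
Their intersection $K'$ satisfies $\mathbb P(Z\in K')\le\mathbb P(Z\in K)+p\tau$.

**Part (2) Uniform control of empirical probabilities.** Condition on $\mathcal L$. Consider the events $\{Y=1,Z\notin H\}$ for $H\in\mathcal L$, and the events $\{Z\in A\}$ for intersections $A$ of at most $J$ members of $\mathcal L$. There are at most $2|\mathcal L|^J$ of them.

By Hoeffding's inequality and a union bound, with probability at least $1-\alpha/2$ all their empirical probabilities are within $\tau$ of the true ones. We work on this event and the event of Part (1).

Each $H_j'$ then belongs to $\mathcal L'$. Moreover, every $H\in\mathcal L'$ satisfies $\mathbb P(Y=1,Z\notin H)\le3\tau$. Hence
$$\mathbb P(Y=1,Z\notin\hat K)\le3J\tau=3\varepsilon/16.\tag{6}$$

**Part (3) Greedy selection.** Let $\Gamma_i=\mathbb P_{n'}(Z\in K_i)-\mathbb P_{n'}(Z\in K')$. Then
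$$\Gamma_i\le\sum_{j=1}^p\mathbb P_{n'}(Z\in K_i\setminus H_j').$$
Some $H_j'$ therefore removes empirical mass at least $\Gamma_i/p$ from $K_i$, and the greedy choice removes at least as much. Thus $\Gamma_{i+1}\le(1-1/p)\Gamma_i$, and $\Gamma_J\le e^{-J/p}\le\varepsilon/8$.

Since $p\le J$, Part (2) applies to both $\hat K$ and $K'$. It follows that
$$\mathbb P(Z\in\hat K)\le\mathbb P(Z\in K)+(p+2)\tau+\varepsilon/8\le\mathbb P(Z\in K)+\varepsilon/4.\tag{7}$$

For every set $A$,
$$\operatorname{err}(A)=\mathbb P(Z\in A)-\mathbb P(Y=1)+2\,\mathbb P(Y=1,Z\notin A).$$
By (6) and (7), $\operatorname{err}(\hat K)\le\operatorname{err}(K)+5\varepsilon/8$. This proves the accuracy claim.

**Part (4) Complexity.** We have $D=O(L)$ and $1/\eta=e^{O(L)}$, so one update takes $d^{O(L)}$ observations and operations. The other parameters satisfy the following bounds.

| | $\log(1/\delta)$ and $S$ | $\log(1/q)$ | $\delta^{-1}q^{-S}$ |
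|---|---|---|---|
| Hypercube | $O(L^3)$ | $O(L\log d)$ | $d^{O(L^4)}$ |
| Gaussian | $O(L)$ | $O(L)$ | $e^{O(L^2)}$ |

There are $MS$ updates in total, and $|\mathcal L|\le M(S+1)+1$. Steps 2–4 of Algorithm 2 take time polynomial in $d$, $J$, $1/\tau$, $|\mathcal L|$ and $\log(2/\alpha)$. The stated bounds follow. ∎

### E.2 Proof of Corollary 6

Run Algorithm 2 with $p=B=1$ and $\alpha=0.1$, and return $K_1$, which is a single halfspace. Part (3) above gives $\Gamma_1\le0$. Inequalities (6) and (7) therefore hold for $K_1$, and the conclusion follows in the same way. ∎

### E.3 Proof of Corollary 7

Generate labeled data as follows. With probability $1/2$, draw $Z\sim\pi(\cdot\mid K)$ and set $Y=1$. Otherwise, simulate $Z\sim\pi$ and set $Y=0$. Assumptions 1 and 2 hold with $B=1/\gamma$, and
$$\operatorname{err}(A)=\frac{\pi(K\setminus A)}{2\pi(K)}+\frac{\pi(A)}2.$$

Apply Theorem 5 with $\alpha=0.1$ and accuracy $\varepsilon'=\varepsilon\gamma/6$. Its two conclusions give $\pi(\hat K)\le\pi(K)+2\varepsilon'$ and $\pi(K\setminus\hat K)\le2\varepsilon'$. Therefore
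$$\pi(K\triangle\hat K)=\pi(\hat K)-\pi(K)+2\pi(K\setminus\hat K)\le6\varepsilon'\le\varepsilon\,\pi(K).\qquad∎$$
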